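# Routing symmetric demands in arbitrary digraphs with constant congestion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polylogarithmic approximation with congestion 11 for maximum vertex-disjoint paths with symmetric demands in arbitrary digraphs. Such a result was previously known for planar and minor-free digraphs. It follows from a structural theorem: every digraph of directed treewidth $w$ has a crossbar of size $w/\operatorname{polylog}w$ and congestion 7. We deduce bounds for constant-congestion cycle packings and brambles that are optimal up to polylogarithmic factors.

## 1. Introduction

A family of paths, walks or subgraphs has *congestion* $c$ if every vertex lies in at most $c$ of its members.

In the problem Sym-Dir-NDP we are given a digraph and $k$ pairs $\{s_j,t_j\}$. To *route* a pair is to choose a path from $s_j$ to $t_j$ and a path from $t_j$ to $s_j$. The goal is to route many pairs with small congestion. Let LP be the maximum of $\sum_j x_j$ such that $x_j\le1$ units of flow can be sent in both directions for every pair $j$, with total flow at most 1 through each vertex. At most $c\cdot\mathrm{LP}$ pairs can be routed with congestion $c$.

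### Previous results

In undirected graphs, polylogarithmic approximations with constant congestion are due to Chuzhoy [9], Chuzhoy and Li [11], and Chekuri and Ene [5]. In digraphs with one-way demands, routing with congestion $c$ is $|V|^{\Omega(1/c)}$-hard to approximate [10].

Chekuri and Ene [6] proposed symmetric demands as a tractable directed model, and gave a polylogarithmic approximation when flows may split. For paths, Chekuri, Ene and Pilipczuk [7] obtained a polylogarithmic approximation with congestion 5 in planar digraphs. Carpenter, Salmasi and Sidiropoulos [4] extended this to minor-free digraphs. Masařík et al. [17] describe the general case as "widely open", and I know of no later solution.

For general digraphs, the best related structural bounds I know are these.

- A digraph without $k$ cycles of congestion 4 has a feedback vertex set of size $O(k^4)$ [17].
- Directed treewidth $O(k^{48}\log^{13}k)$ forces a bramble of size $k$ and congestion 8 [18]. For congestion 2 the bound is $O(k^{96}\log^{23}k)$ [3].
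- A recent preprint [2] gives a polynomial Directed Grid Theorem, of degree about $2\cdot10^7$.

These bounds lose polynomial factors, whereas the routing problem needs a near-linear bound.

### New results

**Theorem 1.** A randomized polynomial-time algorithm, given any instance of Sym-Dir-NDP with $k\ge2$ pairs, routes $\Omega(\mathrm{LP}/\log^{O(1)}k)$ pairs with congestion 11, with high probability.

A vertex set $T$ is *$\rho$-well-linked* if any two disjoint subsets $A,B\subseteq T$ of equal size can be matched by $A$–$B$ paths of congestion $\rho$. A set $X$ is a *$c$-crossbar* if, for every family of disjoint pairs from $X$, there is a family of closed walks of congestion $c$, one through each pair.

**Theorem 2.** There is an absolute constant $C$ such that the following holds for each integer $\rho\ge1$ and all sufficiently large even $N$. Let $T$ be a $\rho$-well-linked set of $N$ vertices in a digraph. Then there are a directed path $P$ and a 7-crossbar $X\subseteq V(P)$ such that:

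1. $|X|\ge N/\log^C N$.
2. If $A\subseteq T$ and $X'\subseteq X$ with $|X'|\ge|X|/5$, then there are at least $|A|/\log^C N$ disjoint paths from $A$ to $X'$. The same holds from $X'$ to $A$.

All these objects, and the closed walks for any given pairs, can be found in randomized polynomial time.

**Corollary 3.** For $k\ge2$:

- (a) Every digraph has $k$ distinct cycles of congestion 7 or a feedback vertex set of size $O(k\log^{O(1)}k)$.
- (b) Directed treewidth $O(k^2\log^{O(1)}k)$ forces a bramble of size $k$ and congestion 8. Its members are strongly connected and pairwise intersect.

Both bounds are optimal up to polylogarithmic factors. This is clear for (a), and follows from [12] for (b); see [3]. Part (b) lowers the exponent 48 of [18] to 2 at the same congestion. I do not improve the known bounds for smaller congestion.

### Method

Campos, Costa, Lopes and Sau [1] link terminals to a bramble. They give each bag an auxiliary vertex and apply Menger's theorem to copies of the digraph and its reverse. This gives no control over which source reaches which bag, but it controls how often each bag is used.

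Our Lemma 4 resembles a two-sided, capacitated form of this idea, with bags that we call *hubs*. Rounding a flow preserves the in-degree and out-degree of each hub up to an additive error. If there are slightly fewer hubs than terminals, the total error is negligible. The digraph on the hubs is then almost Eulerian, so it suffices to make it an *undirected* expander.

We also adapt the confluent-flow algorithm of [8], Chuzhoy's clustering argument [9], the sparse/dense dichotomy of Reed and Wood [21], and Local Lemma rounding [16].

## 2. Tools

Logarithms are to base 2. A *linkage* is a family of vertex-disjoint directed paths, which may be single vertices. A *measure* is a nonnegative function on the vertices, extended additively to sets.

For a real function $f$ on the arcs, $\operatorname{div}f(v)$ is the outflow at $v$ minus the inflow. A *flow from $\sigma$ to $\tau$* is a function $f\ge0$ with $\operatorname{div}f=\sigma-\tau$. Its *load* at $v$ is $\sigma(v)$ plus the inflow, which equals $\tau(v)$ plus the outflow.

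We use the following published results.

**Cut-matching game [14].** Let $q$ be even. In each round a player bisects $[q]$, and an adversary returns a perfect matching between the halves. The player has a randomized polynomial-time strategy such that, with high probability, after $O(\log^2q)$ rounds at least $\frac12\min(|S|,q-|S|)$ matching edges leave every $S\subseteq[q]$.

**Product multicommodity flows [15].**

- **(LR1)** Let $\mu$ be a measure supported on $p$ vertices of an undirected graph. A cut minimizing $e(S,\bar S)/\min(\mu(S),\mu(\bar S))$ up to a factor $O(\log p)$ can be found in polynomial time.
- **(LR2)** Let $h_1,\dots,h_q$ be vertices, not necessarily distinct, of a capacitated digraph. Suppose every vertex set containing exactly $a$ of them has outgoing capacity at least $\phi\min(a,q-a)$. Then one unit can be sent from $h_i$ to $h_j$ for all $i,j$ simultaneously, with each arc carrying $O(q\log q/\phi)$ times its capacity.

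**Local Lemma [19].** Consider bad events determined by independent variables. Suppose that, for each event, the events sharing a variable with it (itself included) have total probability at most $1/4$. Then all the events can be avoided, and the resampling algorithm does so efficiently.

We also need two rounding lemmas.

**Lemma 4 (representatives).** Suppose there is a flow from $\sigma$ to $\tau$ of load at most $K$. Let $(O_h)$ be disjoint sets covering $\operatorname{supp}\sigma$, and let $(I_h)$ be disjoint sets covering $\operatorname{supp}\tau$. Then there is a linkage from $\operatorname{supp}\sigma$ to $\operatorname{supp}\tau$ such that, for each $h$:

- the number of paths starting in $O_h$ is $\sigma(O_h)/K$, rounded up or down;
- the number of paths ending in $I_h$ is $\tau(I_h)/K$, rounded up or down.

*Proof.* For each $O_h$ add a vertex with arcs to $O_h\cap\operatorname{supp}\sigma$. For each $I_h$ add a vertex with arcs from $I_h\cap\operatorname{supp}\tau$. Add a root with arcs to the vertices of the first kind and from those of the second.

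The flow divided by $K$ extends to a circulation. Its throughput is at most 1 at the original vertices, and is $\sigma(O_h)/K$ or $\tau(I_h)/K$ at the vertex of each set. By flow integrality, there is an integral circulation in which each throughput is rounded up or down. It contains the required linkage. ∎

The next lemma is an additive version of the confluent-flow theorem of [8]. The proof is their algorithm with a shifted potential.

**Lemma 5 (balanced forests).** Let $Q_1,\dots,Q_n$ be disjoint vertex sets. Suppose there is a flow of load at most $K$ from $\tau$ to a measure $\tau'$ supported on $\bigcup Q_h$. Then there are disjoint sets $I_1,\dots,I_n$ covering $\operatorname{supp}\tau$ such that every vertex of $I_h$ has a path to $Q_h$ inside $I_h$, and
$$\tau(I_h)\le\tau'(Q_h)+K\log n .$$

*Proof.* Add a sink $h$ for each $Q_h$, and extend the flow so that $h$ receives $\tau'(Q_h)$ from $Q_h$. Make the flow acyclic. Throughout, we delete arcs with zero flow and merge parallel arcs.

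Sinks will absorb vertices together with their supplies. Define $e_h$ so that the inflow of $h$ plus its absorbed supply equals $\tau'(Q_h)+Ke_h$. Initially every $e_h$ is 0 and every sink is *active*. We keep the outflow of every non-sink at most $K$, and we never increase $\Psi=\sum_{h\text{ active}}2^{e_h}$.

Let $D$ consist of the current arcs and the reverses of the arcs entering sinks. While an arc remains, apply the first applicable operation.

1. If a non-sink has exactly one out-neighbour, and this is a sink, contract it into that sink.

2. If $D$ has a directed cycle of length at least 3, decrease the flow on its forward arcs and increase the flow on its reversed arcs, at equal rates, until an arc vanishes. No $e_h$ changes and no outflow increases.

3. Otherwise, note that every non-isolated vertex has an out-arc in $D$. So $D$ has a strong component with at least two vertices and no outgoing arc. It has no cycle of length at least 3, so it is a bidirected tree. Since the flow is acyclic, each tree edge joins a sink to a non-sink.

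   Operation 1 does not apply, so a leaf of the tree is a sink $j$ with a unique in-neighbour $u$, and $u$ has an arc to another sink $l$. Let the flows on $ul$ and $uj$ be $aK$ and $bK$. Then $a+b\le1$.

   If $e_j+a\le e_l$, move the flow of $ul$ onto $uj$. By convexity, $\Psi$ does not increase. Otherwise, move the flow of $uj$ onto $ul$ and deactivate the now isolated sink $j$. The change in $\Psi$ is
$$2^{e_l}(2^b-1)-2^{e_j}\le2^{e_l}(2^{1-a}-1-2^{-a})\le0 .$$

Each operation removes an arc, and at the end all supply has been absorbed. Let $I_h$ be the set absorbed by $h$. When a vertex is absorbed, it lies in $Q_h$ or has an original arc to a vertex already in $I_h$. This gives the paths. Finally, $\Psi\le n$ gives $e_h\le\log n$ for active sinks, and deactivating $h$ only decreases $e_h$. ∎

## 3. Clusters

Sections 3–6 prove Theorem 2.

### An Eulerian setting

As in [7], play the cut-matching game on $T$. Answer each bisection $(A,B)$ with $A$–$B$ paths of congestion $\rho$, and also take such paths from $B$ to $A$. Let $G=(V,E)$ be the union of all these paths, keeping parallel arcs. It suffices to work in $G$.

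Every vertex of $G$ has equal in-degree and out-degree, at most $\Delta=O(\rho\log^2N)$. Let $d(S)$ be the number of arcs with exactly one end in $S$. Exactly half of them leave $S$.

A *terminal measure of mass $k$* is a measure $\pi\le1$ with $\pi(V)=k\ge N/2$, with $|\operatorname{supp}\pi|\le k^2$, and with
$$d(S)\ge\min\{\pi(S),\pi(V\setminus S)\}\quad\text{for all }S\subseteq V.$$
Thus $\pi_0=\frac12 1_T$ is a terminal measure. Since $N$ is large, $\Delta\le\log^3k$. The symbols $\tilde O$ and $\tilde\Omega$ hide factors $\log^{O(1)}k$ with absolute exponents.

Given $\pi$, call $S$ *light* if $\pi(S)\le k/2$. A measure $\mu$ is *$\gamma$-attached* if $\mu(S)\le\gamma d(S)$ for every light $S$. It is *attached* if this holds with $\gamma=\tilde O(1)$. Any measure bounded by a sum of $\tilde O(1)$ attached measures is attached.

Put $c(S)=d(S)+\pi(S)$. This is the cut function of the undirected graph obtained by adding a root joined to each $v$ with capacity $\pi(v)$. For $U\subseteq V$, define a measure on $U$ by
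$$\mu_U(v)=\pi(v)+\#\{\text{arcs between }v\text{ and }V\setminus U\}.$$
Its mass is $c(U)$.

**Lemma 6.**

- (a) If $\sigma,\tau$ are $\gamma$-attached and have equal mass, there is a flow from $\sigma$ to $\tau$ of load at most $4\gamma\Delta$.
- (b) If $c(S)\ge s$ for all $S\supseteq U$, there is a 2-attached measure $\nu\le\mu_U$ of mass $s$.

*Proof.* (a) We have $|\sigma(S)-\tau(S)|\le\gamma d(S)$ for light $S$, and hence for all $S$ by complementation. Max-flow min-cut gives a flow of at most $2\gamma$ on each arc. Singletons are light, so $\sigma(v)\le2\gamma\Delta$.

(b) Send $s$ units of undirected flow from $U$ to the root, along paths that meet $U$ only in their first vertex. Let $\nu(v)$ be the amount starting at $v$. Then $\nu\le\mu_U$, and $\nu(S)\le c(S)\le2d(S)$ for light $S$. ∎

### Finding clusters

The *ports* of $U$ are its vertices that have an arc to or from $V\setminus U$. Let $Z_U$ be the set of ports. Call $U$ a *cluster* if:

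- **(C1)** $\tilde\Omega(k)\le|Z_U|\le\tilde O(k)$.
- **(C2)** $1_{Z_U}$ is attached.
- **(C3)** For all $D,D'\subseteq Z_U$ of equal size, some real function $g$ on the arcs of $G[U]$ has $\operatorname{div}g=1_D-1_{D'}$ and $|g|\le\tilde O(1)$.

Condition (C3) is undirected, since $g$ may be negative.

Let $L=\Theta(\log^2k)$ be a number of rounds sufficient for the cut-matching game on at most $k$ points. Put $r=2^{18}L^5$ and $R=L+2+Lr$.

**Lemma 7.** There is an absolute constant $C_1$ such that, given a terminal measure $\pi$ of mass $k$, we can find either

- $R-1$ disjoint clusters, or
- a terminal measure $\pi'$ of mass at least $2k$ such that every $\pi$-light set $S$ with $d(S)\le k/\log^{C_1}k$ is $\pi'$-light.

*Proof.* With $C_0$ a large constant, put
$$s=\frac{k}{32R^3},\quad \varepsilon=\frac1{16R^2},\quad \beta(x)=\frac{\varepsilon}{30\log^2(x+k)},\quad \alpha(b)=\frac1{C_0R^2\log^3(b+k)}.$$
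The function $\beta(x)$ is decreasing and $x\beta(x)$ is increasing. Call a set *small* if it is contained in some $S$ with $c(S)<s$. Write $e(S,S')$ for the number of arcs between $S$ and $S'$, in either direction.

**Step 1.** *Any $W\subseteq V$ can be partitioned, cutting at most $\varepsilon c(W)$ arcs, so that each piece $U$ is small or satisfies the following, where $b=c(U)\ge s$:*

- (i) $e(S,U\setminus S)\ge\alpha(b)\min\{\mu_U(S),\mu_U(U\setminus S)\}$ for all $S\subseteq U$.
- (ii) $(s/b)\mu_U$ is $(2+1/\beta(s))$-attached.

For a cut of a piece $U$, let $x\le y$ be the $\mu_U$-masses of its sides, and let $z$ be its number of arcs. Call the cut *cheap* if $z\le x\beta(x)$. Starting from $W$, apply two tests to each non-small piece, and split it whenever a cheap cut is found.

The first test is (LR1). Since $|\operatorname{supp}\mu_U|\le b+k^2$, it finds a cheap cut whenever (i) fails.

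For the second test, take $\nu$ from Lemma 6(b). Try to write $\nu-(s/b)\mu_U=\operatorname{div}g$ in $G[U]$ with $|g|\le1/\beta(s)$. Success gives (ii). Both measures have mass $s$ and are at most $\mu_U$. So failure gives, by max-flow min-cut, a cut with $z<\beta(s)\min(x,s)\le x\beta(x)$.

To count the cut arcs, let $\varphi(t)=2-1/\ln(t+3)$ and consider the potential $\sum_Uc(U)\varphi(c(U))$. Initially it is at most $2c(W)$. A split replaces $b=x+y$ by $x+z$ and $y+z$. If $z=0$, the potential does not increase. If $z\ge1$, then $x\ge3z\ge3$, so $x+z\le4x/3$ and $y+z\le b$. As $b\ge2x$, the potential drops by at least
$$x\bigl(\varphi(2x)-\varphi(4x/3)\bigr)-4z\ \ge\ \frac{x}{5\log^2(x+k)}-4z\ \ge\ \frac{2z}{\varepsilon}.$$
This proves Step 1.

**Step 2.** *There are $R$ disjoint non-small sets satisfying (i) and (ii).*

Maintain a partition of $V$ whose parts $A$ satisfy $c(A)<s$, starting with singletons. Let $m$ be the number of arcs between different parts. All parts are light, so $2m\ge k$. Hence $\sum_Ac(A)=2m+k\le4m$.

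Colour the parts independently and uniformly with $R$ colours. Let $W_j$ be the union of the parts of colour $j$, and let $m_j$ count the arcs between different parts of colour $j$. Its mean is $m/R^2$. Each arc between parts shares a part with at most $2s$ such arcs, so its variance is at most $2sm/R^2$. By Chebyshev's inequality,
$$\Pr[m_j<m/(2R^2)]\le8sR^2/m\le1/(2R).$$
So we can choose a colouring with $m_j\ge m/(2R^2)$ for all $j$.

Apply Step 1 to each $W_j$. This cuts at most $4\varepsilon m<m_j$ arcs inside $W_j$. If every $W_j$ has a non-small piece, we are done. Otherwise, take a colour all of whose pieces are small, and replace its parts by these pieces. This decreases $m$.

It remains to restore the condition $c(A)<s$. Given a small part $U$ with $c(U)\ge s$, choose $U'\supseteq U$ minimizing $c$. Replace $U$ by $U'$, and every other part $A$ by $A\setminus U'$. Cut functions satisfy
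$$c(A\setminus U')+c(U'\setminus A)\le c(A)+c(U').$$
Since $U'\setminus A\supseteq U$, we get $c(A\setminus U')\le c(A)$. Thus repeating this operation restores the condition without increasing $2m+k$. As $m$ decreases in every iteration, Step 2 terminates.

**Step 3.** Suppose one of the $R$ sets has $\alpha(b)b\ge2k$. Put $\pi'=\alpha(b)\mu_U$. Then $\pi'\le\alpha(b)(2\Delta+1)\le1$, and its support has size at most $b+k^2\le(\alpha(b)b)^2$. By (i), it is a terminal measure. By (ii), every $\pi$-light $S$ with $d(S)\le s/(4+2/\beta(s))$ has $\mu_U(S)\le b/2$. This is the second outcome.

Otherwise all $R$ sets have $b=\tilde O(k)$, and so $1/\alpha(b)=\tilde O(1)$. Since $1_{Z_U}\le\mu_U$, condition (ii) gives (C2), and (i) gives (C3) by max-flow min-cut. All but at most one of the sets are light. A light one has $d(U)\ge c(U)/2\ge s/2$, so $s/(4\Delta)\le|Z_U|\le b$. This is (C1). ∎

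Apply Lemma 7 repeatedly, starting from $\pi_0$. The mass cannot exceed $|V|$, so we eventually obtain clusters. From now on, $\pi$ is the final measure and $k$ is its mass. Since $x/\log^{C_1}x$ is increasing for large $x$, the successive conclusions compose to give:

$$\text{every }\pi_0\text{-light set }S\text{ with }d(S)\le N/(2\log^{C_1}N)\text{ is }\pi\text{-light.}\tag{1}$$

## 4. Joining the clusters

A *junction* for three clusters is a family of at most four directed paths whose union is weakly connected. Among the ends of these paths, one port of each of the three clusters is designated.

**Lemma 8.** There are an even $q\le k$ with $q=\tilde\Omega(k)$, distinct clusters $A_0,\dots,A_L,B_1,\dots,B_L$, and, for each *stage* $t\in[L]$, a set of $q$ junctions for $(A_{t-1},B_t,A_t)$. Within a stage, all designated ports are distinct. The paths of all $Lq$ junctions together have congestion 2.

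*Proof.* Divide the clusters into $A_0,\dots,A_L$ and groups $\mathcal B_1,\dots,\mathcal B_L$ of $r$ clusters each. For each $t$ we construct two linkages, called *fans*.

Choose the same number $\tilde\Omega(k)$ of ports in each cluster of $\mathcal B_t$, and $r$ times as many ports of $A_{t-1}$. Lemmas 6(a) and 4 give a linkage $F_t$ from ports of $A_{t-1}$, with $\tilde\Omega(k)$ paths ending at ports of each cluster of $\mathcal B_t$. Apply the same lemmas from ports of $A_t$ to the ends of $F_t$, obtaining a linkage $F'_t$.

After discarding paths, $F_t$ and $F'_t$ have the same set of last vertices, with exactly $p=\tilde\Omega(k)$ in each cluster of $\mathcal B_t$. We use the same $p$ for all $t$.

A *bundle* consists of the $p$ paths of one fan that end in one cluster. Put $\eta=1/(8L)$. Two bundles from different stages *clash* if the bipartite intersection graph of their paths has a matching of size at least $\eta p$. Choose an even $q=\tilde\Omega(k)$ with $q\le\min\{k,\eta^3p/(2L)\}$.

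**Case 1: every bundle clashes with fewer than $r/(4L)$ bundles of each fan from another stage.**

Choose $B_t\in\mathcal B_t$ greedily, so that neither of its bundles clashes with a bundle chosen earlier. Fewer than $2L\cdot2\cdot r/(4L)=r$ candidates are excluded.

By Kőnig's theorem, two chosen bundles from different stages become disjoint after fewer than $\eta p$ paths are deleted. Do this for all such pairs. Each stage loses at most $4L\eta p=p/2$ paths, so at least $p/2\ge q$ ports of $B_t$ keep both their paths. Take $q$ of these pairs of paths as junctions. Different stages are disjoint, and each stage uses two linkages.

**Case 2: some bundle $Q$ clashes with $r'\ge2^{16}L^4$ bundles of a fan $F$.**

For each of the corresponding $r'$ clusters $B$, fix a matching that witnesses the clash. Let $Q_B\subseteq Q$ be its set of matched paths, so $|Q_B|\ge\eta p$.

By convexity, the average of $|Q_B\cap Q_{B'}\cap Q_{B''}|$ over ordered triples is at least $\eta^3p$. Call three distinct clusters a *good triple* if this intersection has size at least $\eta^3p/2$. At most $3r'^2$ ordered triples have a repeated entry, so there are at least $\eta^3r'^3/24$ unordered good triples.

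Repeatedly delete a cluster that lies in fewer than $\eta^3r'^2/24$ remaining good triples. Some triples survive, and each surviving cluster lies in more than $5Lr'$ of them. Two given clusters lie together in at most $r'$ triples. We can therefore greedily choose distinct clusters, renamed $A_0,B_1,A_1,\dots,B_L,A_L$, such that each $\{A_{t-1},B_t,A_t\}$ is good.

For each $t$, choose $q$ paths in $Q_{A_{t-1}}\cap Q_{B_t}\cap Q_{A_t}$ that were not chosen before. Each of them, together with its three matched paths of $F$, forms a junction. No path is used twice, and $Q$ and $F$ are linkages. ∎

In each junction, choose at most three intersection vertices that connect its paths, and cut its paths at these vertices. Call the resulting subpaths *links*. A junction has $O(1)$ links. Viewed as edges between their ends, they form a connected graph containing the designated ports. Every vertex of $G$ is interior to at most two links.

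The measure counting the ends of all links is attached. Indeed, a junction meeting a light set $S$ either has its $B_t$-port in $S$ or contains an arc counted by $d(S)$. There are $\tilde O(1)\,d(S)$ junctions of the first kind, by (C2), and at most $2d(S)$ of the second.

## 5. An almost Eulerian digraph of hubs

**Lemma 9.** Some directed path $P$ supports a 2-attached measure $\nu$ of mass $k/2$.

*Proof.* Run depth-first search until the set $W$ of unvisited vertices first becomes light. Let $P$ be the current stack and $F$ the set of finished vertices. Then $F$ is also light, and no arc goes from $F$ to $W$.

Let $S\supseteq V(P)$. Every arc leaving $F\setminus S$ enters $S$, and every arc entering $W\setminus S$ leaves $S$. Since $G$ is Eulerian, both $d(F\setminus S)$ and $d(W\setminus S)$ are at most $d(S)$. Hence $k\le\pi(S)+2d(S)\le2c(S)$. Apply Lemma 6(b). ∎

### The hubs

Call $A_1,\dots,A_{L-1},B_1,\dots,B_L$ the *working clusters*. Let $\gamma=\tilde O(1)$ be an integer that bounds $|g|$ in (C3). For a vertex $v$ of a working cluster $U$, let $a_U(v)$ count the arcs from $V\setminus U$ to $v$, and let $b_U(v)$ count the arcs from $v$ to $V\setminus U$. Put
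$$\sigma_U=\gamma a_U+1_{Z_U},\qquad \tau_U=\gamma b_U+1_{Z_U},$$
$$\sigma=\sum_{\text{links }u\to v}(1_u+1_v)+2\sum_U\sigma_U,\qquad \tau=\sum_{\text{links }u\to v}2\cdot1_v+2\sum_U\tau_U .$$
The measures $\sigma$ and $\tau$ are attached and have the same mass $M=\tilde O(k)$.

Let $n=\lfloor k/\log^{C_2}k\rfloor$, where the large constant $C_2$ is fixed in Section 6. **No hidden exponent in this section depends on $C_2$.**

We have $\nu(v)\le4\Delta\le k/(8n)$ for every vertex $v$. So $P$ contains consecutive disjoint segments $P_1^-,P_1^+,\dots,P_n^-,P_n^+$, each of $\nu$-mass at least $k/(8n)$. Let $P_h$ be the subpath formed by $P_h^-$ and $P_h^+$, and let $x_h$ be the last vertex of $P_h^-$.

Restrict $\nu$ to $\bigcup_h P_h^-$ and rescale it to have mass $M/n$ on each $P_h^-$. The result is at most $(8M/k)\nu$, so it is attached. Lemmas 6(a) and 5 now give disjoint sets $I_h$ covering $\operatorname{supp}\tau$, such that each vertex of $I_h$ reaches $P_h^-$ inside $I_h$.

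The same argument in the reverse digraph gives disjoint sets $O_h$ covering $\operatorname{supp}\sigma$, such that each vertex of $O_h$ is reachable from $P_h^+$ inside $O_h$. These sets satisfy
$$\sigma(O_h),\ \tau(I_h)\le M/n+\tilde O(1),\qquad \sum_h|\sigma(O_h)-\tau(I_h)|=\tilde O(n).\tag{2}$$
The second bound follows from the first because both total masses equal $M$.

*Hub* $h$ is the set $I_h\cup V(P_h)\cup O_h$. Every vertex lies in at most three hubs. Inside hub $h$ there is a walk through $x_h$ from any vertex of $I_h$ to any vertex of $O_h$. Write $\operatorname{in}(v)=h$ for $v\in I_h$, and $\operatorname{out}(v)=h$ for $v\in O_h$.

### The hub digraph

We build a weighted multidigraph $H$ on $[n]\cup\{\infty\}$. A path of $G$ from $u$ to $v$ is *represented* by an arc $\operatorname{out}(u)\to\operatorname{in}(v)$. Such arcs are *real*. Arcs incident with $\infty$ are *virtual* and represent nothing.

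For each link from $u$ to $v$, represent both the link and the one-vertex path $v$ by arcs of weight 1. These two arcs join $\operatorname{out}(u)$ to $\operatorname{out}(v)$ if directions are ignored. So each junction gives a weakly connected subgraph of $H$ that contains $\operatorname{out}(z)$ for each of its designated ports $z$.

Each working cluster $U$ will receive exactly one *request*, which is a pair $D,D'\subseteq Z_U$ of equal size. To answer it, take $g$ from (C3). The constant function 1 on the arcs of $G[U]$ has divergence $a_U-b_U$. Hence the two nonnegative functions $\gamma\pm g$ are flows in $G[U]$
$$\text{from}\quad \sigma_U\pm(1_D-1_{D'})\quad\text{to}\quad\tau_U .$$
Their load is at most $K=2\gamma\Delta+1$.

Apply Lemma 4 with the sets $O_h\cap U$ and $I_h\cap U$ to obtain linkages $\mathcal L_U^+$ and $\mathcal L_U^-$ in $G[U]$. Represent each of their paths by an arc of weight $K$. For every $h$, also add virtual arcs $h\to\infty$ and $\infty\to h$ of weight $K$.

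**Claim.** There are a bijection $\psi:D\to D'$ and undirected paths from $\operatorname{out}(z)$ to $\operatorname{out}(\psi(z))$, for $z\in D$, that use only arcs added for $U$. The number of these paths through any arc is at most its weight.

*Proof.* Assign $K/2$ to the arcs representing $\mathcal L_U^+$, and $-K/2$ to those representing $\mathcal L_U^-$. By Lemma 4, the divergence at $h$ differs from $|D\cap O_h|-|D'\cap O_h|$ by at most $2K$. These errors sum to zero and can be corrected along the virtual arcs. The demands and capacities are integers, so there is an integral undirected flow with the same divergence. Decompose it into paths. ∎

### The requests

For $1\le t<L$, the request at $A_t$ consists of its designated ports from stage $t$ and those from stage $t+1$. The resulting bijections and paths join the junctions into $q$ weakly connected subgraphs of $H$, called *threads*. Each thread contains one junction from each stage. Let $h_j=\operatorname{out}(z)$, where $z$ is the $B_1$-port of thread $j$.

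Now play the cut-matching game on the threads. In round $t$, the bisection splits the designated ports of $B_t$ into two halves. Use these halves as the request at $B_t$, and return the bijection from the Claim as the matching.

The two source measures used in a cluster $U$ sum to $2\sigma_U$, whatever the request was. So the real out-weight of $h$ is within $4KL$ of $\sigma(O_h)$, and its real in-weight is within $4KL$ of $\tau(I_h)$. By (2), we can make $H$ Eulerian by adding further virtual arcs of total weight $\tilde O(n)$. This completes $H$.

**Lemma 10.**

- (a) The virtual arcs have total weight $\tilde O(n)$.
- (b) For each $h\in[n]$, both its real out-weight and the number of $j$ with $h_j=h$ are $\tilde O(k/n)$.
- (c) If $S\subseteq V(H)$ contains $h_j$ for exactly $a$ indices $j$, then the arcs leaving $S$ have weight at least $\min(a,q-a)/(4L)$.

*Proof.* Part (a) holds by construction. Part (b) follows from (2), since at most $\sigma(O_h)$ indices have $h_j=h$.

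For (c), suppose that $x$ threads and $y$ of the paths realizing matching edges have vertices on both sides of $S$. The threads and these paths jointly respect the arc weights. So the total weight across $S$ is at least $x+y$.

Consider a matching edge $ij$ with $h_i\in S$ and $h_j\notin S$. Thread $i$, thread $j$, or the path realizing $ij$ must cross $S$. Each thread is incident with $L$ matching edges, so $Lx+y\ge\frac12\min(a,q-a)$. Since $H$ is Eulerian, half the crossing weight leaves $S$. ∎

## 6. Proof of Theorem 2

### Random closed walks

By Lemma 10(c) and (LR2), there are random directed paths $W_{ij}$ from $h_i$ to $h_j$ in $H$ with the following property. For uniformly random $(i,j)\in[q]^2$, an arc of weight $w$ is used with probability $\tilde O(w/k)$.

By Lemma 10(a), some virtual arc is used with probability $\tilde O(n/k)$. **Fix $C_2$ so that this probability is at most $1/16$.** From now on $n=\tilde\Omega(k)$.

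For $j\in[q]$, define a random closed walk $\Gamma_j$ as follows. Choose $u\in[q]$ uniformly, and follow $W_{ju}$ and then $W_{uj}$. If a virtual arc occurs, set $\Gamma_j=\emptyset$ instead. Call $j$ *good* if $\Pr[\Gamma_j=\emptyset]\le1/4$. This probability is at most $1/8$ on average, so at least $q/2$ indices are good.

Put
$$p_j(h)=\Pr[h\in\Gamma_j],\qquad \omega(i,j)=\sum_{h\in[n]}p_i(h)p_j(h).$$
Every vertex of a path is its last vertex or the tail of one of its arcs. So Lemma 10(b) gives $\sum_jp_j(h)=\tilde O(1)$ for every $h$. Hence $\sum_{i,j}\omega(i,j)\le\Lambda q$ for some $1\le\Lambda=\tilde O(1)$.

Sample each good index independently with probability $\zeta=1/(256\Lambda)$. Delete each sampled $i$ for which the sum of $\omega(i,j)$ over the other sampled $j$ exceeds $1/64$. The expected number of surviving indices is at least
$$\zeta q/2-64\zeta^2\Lambda q=\zeta q/4 .$$
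We obtain a set $J$ of $\tilde\Omega(k)$ good indices such that
$$\sum_{j\in J\setminus\{i\}}\omega(i,j)\le\frac1{64}\quad\text{for all }i\in J.\tag{3}$$

The $h_j$ with $j\in J$ are distinct, since $h_i=h_j$ would give $\omega(i,j)\ge9/16$. Put
$$X=\{x_{h_j}:j\in J\}\subseteq V(P).$$
Then $|X|=\tilde\Omega(k)$. Since $k\ge N/2$, assertion 1 follows.

### $X$ is a 7-crossbar

Take any disjoint pairs from $J$. Independently for each pair $\{i,j\}$, sample $\Gamma_i$ and $\Gamma_j$ with the same $u$, conditioned on both being nonempty. This condition has probability at least $1/2$. Both walks contain $h_u$, so together they form a closed walk through $h_i$ and $h_j$ that uses only real arcs. It contains a given $h$ with probability at most $2(p_i(h)+p_j(h))$.

For any two pairs, let the bad event be that their closed walks meet. By (3), the bad events involving a fixed pair have total probability at most $4\cdot2/64=1/8$. Each event involves two pairs, so the Local Lemma gives pairwise vertex-disjoint closed walks in $H$.

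Lift these walks to $G$. Replace each arc by the path it represents, and join consecutive paths inside their common hub $h$, passing through $x_h$. Each hub and each represented path is used by at most one lifted walk. The ends of a represented path lie in hubs of that walk. Finally, any vertex of $G$

- lies in at most three hubs,
- is interior to at most two links, and
- lies on at most two paths of the linkages $\mathcal L_U^\pm$, because the clusters are disjoint.

The lifted walks therefore have congestion at most 7.

### Linking $T$ to $X$

Choose $\theta=N/\log^{O(1)}N$ with
$$\theta\le |X|/(40\Delta)\qquad\text{and}\qquad 2\Delta\theta\le N/(2\log^{C_1}N).$$
Let $A$ and $X'$ be as in assertion 2. Suppose a set $Y$ with $|Y|<\theta$ meets every path from $A$ to $X'$.

Let $S$ be the set of vertices of $G-Y$ that cannot reach $X'$ in $G-Y$. Then $A\subseteq S\cup Y$. Every arc leaving $S$ ends in $Y$, so $d(S)\le2\Delta|Y|$.

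At least $|X|/10$ of the paths $P_h$ with $x_h\in X'$ avoid $Y$. For each of them, $P_h^-$ lies outside $S$ and has $\nu$-mass at least 1. Thus
$$\nu(V\setminus S)\ge|X|/10>2d(S).$$
As $\nu$ is 2-attached, $V\setminus S$ is not $\pi$-light. By (1), it is not $\pi_0$-light either. Hence $S$ is $\pi_0$-light, and $|T\cap S|\le2d(S)$. It follows that $|A|\le5\Delta|Y|$.

By Menger's theorem, there are at least $\min\{\theta,|A|/(5\Delta)\}\ge|A|/\log^CN$ disjoint paths from $A$ to $X'$. The other direction is symmetric, using $P_h^+$.

Every step uses flow or matching computations, linear programming, a greedy procedure, random sampling, or an algorithm from Section 2. All loops have polynomially many iterations. This proves Theorem 2. ∎

## 7. Applications

### Proof of Theorem 1

By attaching pendant copies in both directions, we may assume that all terminals are distinct. We use the well-linked decomposition of Chekuri and Ene [6] (see also [7, 4]).

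> There is an absolute constant $\rho$ for which one can find, in polynomial time, vertex-disjoint subgraphs $G_i$ and sets $\mathcal M_i$ of input pairs such that the terminals of $\mathcal M_i$ form a $\rho$-well-linked set in $G_i$, and $\sum_i|\mathcal M_i|=\Omega(\mathrm{LP}/\log^{O(1)}k)$.

Consider one piece, with $N=2|\mathcal M_i|$ terminals. If $N$ is below the constant threshold of Theorem 2, route a single pair. Otherwise apply Theorem 2, and split $X$ into sets $X_1,\dots,X_4$, each of size at least $|X|/5$.

Define four matroids on $\mathcal M_i$. A set of pairs is independent if, respectively,

1. its vertices $s_j$ can be linked into $X_1$;
2. its vertices $t_j$ can be linked from $X_2$;
3. its vertices $t_j$ can be linked into $X_3$;
4. its vertices $s_j$ can be linked from $X_4$.

These are gammoids of $G_i$ or its reverse. By assertion 2, a set of rank $a$ in any of them has at most $a\log^CN$ elements.

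Greedily choose a maximal set $\mathcal I$ that is independent in all four. Every pair lies in the closure of $\mathcal I$ in at least one of the matroids. Hence $|\mathcal I|\ge|\mathcal M_i|/(4\log^CN)$.

Fix the four linkages for $\mathcal I$. For each member of $\mathcal I$, pair its vertex in $X_1$ with its vertex in $X_2$, and its vertex in $X_3$ with its vertex in $X_4$. The crossbar supplies the connecting paths. Concatenate, and shorten the resulting walks to paths. This routes $\mathcal I$ with congestion at most $4+7=11$.

The pieces are disjoint, so their solutions can be combined. Repeating the algorithm and keeping the best feasible solution amplifies the success probability. ∎

### Proof of Corollary 3

We use two standard facts about a digraph of directed treewidth $w$ [13, 20].

- It has a 1-well-linked set of size $\Omega(w)$.
- For every vertex set $W$, one can delete $O(w+1)$ vertices so that each strong component contains at most $|W|/2$ vertices of $W$.

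By the first fact and Theorem 2, for large $w$ there is a 7-crossbar $X$ of size $w/\log^{O(1)}w$ on a directed path $P$.

**(a)** Let $\kappa$ be the maximum number of distinct cycles of congestion 7. Pairing up $X$ gives $\lfloor|X|/2\rfloor$ closed walks. Choose a cycle in each. No cycle is chosen more than seven times, so $\kappa=\Omega(|X|)$. Thus every digraph with a cycle satisfies $w+1=O(\kappa\log^{O(1)}(2\kappa))$.

Let $W$ be a minimum feedback vertex set, which we may assume is nonempty. In each strong component that contains a cycle, delete a separator balanced for its part of $W$, and recurse. After at most $1+\log|W|$ levels no cycle remains. The components at one level are disjoint, so their values of $\kappa$ sum to at most that of the whole digraph. By minimality of $W$,
$$|W|\le(1+\log|W|)\cdot O\bigl(\kappa\log^{O(1)}(2\kappa)\bigr).$$
Hence $|W|=O(\kappa\log^{O(1)}(2\kappa))$.

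**(b)** Put $t=8k$, and take $w$ large enough that $|X|\ge t(t+1)$. Choose disjoint subpaths $S_1,\dots,S_t$ of $P$, each containing $t+1$ vertices of $X$, including both its ends. Label the other vertices of $X$ on $S_i$ as $y_{ij}$, for $j\ne i$.

Pair the two ends of each $S_i$, and pair $y_{ij}$ with $y_{ji}$. Take the closed walks that the crossbar provides for these pairs. Let $B_i$ be the union of $S_i$, the closed walk through its ends, and the closed walks through $y_{ij}$ and $y_{ji}$ for all $j>i$.

Each $B_i$ is strongly connected, and $y_{ji}\in B_i\cap B_j$ for $i<j$. The congestion is at most $7+1=8$. In particular, at least $k$ of the $B_i$ are distinct. ∎
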